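\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}{Theorem}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\bnu{\boldsymbol{\nu}}
\def\Leb{\mathrm{Leb}}

\title{Mixing of von Neumann flows over rotations of $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study {\it mixing} of special flows over rotations of $\T^2$ under piecewise smooth roofs with non-zero mean gradient. Fr\k{a}czek and Lema\'nczyk proved mixing for a special family of rotations with unbounded partial quotients. We show that for an open set of roofs, containing $1+\{x\}\{y\}$, the flow is mixing over {\em every} ergodic rotation. The same holds for a generic smooth roof on the unit square. It holds for a polynomial roof if and only if its mixed derivative has non-zero mean. For linear roofs, the subject of a conjecture of Katok, we find an arithmetic condition on the rotation which is necessary and sufficient for mixing. This condition is satisfied by almost every rotation and by every ergodic algebraic rotation.
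\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is {\em mixing} in the class of two-dimensional von Neumann flows. Von Neumann \cite{vN} showed that a special flow over an irrational rotation of the circle is weakly mixing if its roof is piecewise smooth and has non-zero mean derivative. Such flows are never mixing, by a theorem of Kochergin \cite{Ko}, which Katok \cite{Ka} extended to interval exchanges. The analogous class over rotations of $\T^2$ was introduced by Fr\k{a}czek and Lema\'nczyk \cite{FL2}, and is defined as follows.

Let $Rz=z+\omega$, $\omega=(\alpha,\beta)$, be an ergodic rotation of $\T^2$, so that $1,\alpha,\beta$ are rationally independent. A {\em roof} is a function $f:\T^2\to\R$ with $\inf f>0$ which is piecewise $C^1$. This means that there are non-empty finite sets $\cX,\cY\subset\T$ such that $f$ has a $C^1$ extension to the closure of each rectangle cut out by the lines $\cX\times\T$ and $\T\times\cY$. Put
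$$
A_f:=\int_{\T^2}f_x,\qquad B_f:=\int_{\T^2}f_y.
$$
The special flow $(T_t)=(T^{\omega,f}_t)$ over $R$ and under $f$ is a {\em von Neumann flow} if $(A_f,B_f)\neq(0,0)$. On the vertical lines $Z:=\cX\times\T$ we consider the jump
$$
J(x,y):=f(x+,y)-f(x-,y),
$$
and we write $J'$ for its derivative in $y$, defined for $y\notin\cY$. Our main result is the following.

\begin{theorem}\label{th1}
Assume that $A_f\neq0$, and that either $J'>0$ everywhere or $J'<0$ everywhere. Then $(T^{\omega,f}_t)$ is mixing for every ergodic rotation vector $\omega$.
\end{theorem}

The simplest example is $f(x,y)=1+\{x\}\{y\}$.

Let us compare this with what was known. In \cite{FL2} it is proved that von Neumann flows with piecewise $C^2$ roofs are weakly mixing. For $A_fB_f\ne0$ mixing is obtained there for an uncountable set of vectors whose coordinates have unbounded partial quotients, with denominators interlaced as in a construction of Yoccoz. The proof uses Fayad's criterion \cite{Fa}, which needs the Birkhoff sums to be strongly stretched on their intervals of continuity. For vectors with bounded partial quotients and a restricted class of roofs, \cite{FL2} establishes a weak Ratner property and mild mixing, and gives an example that is not mixing. To our knowledge, it was open whether a von Neumann flow can be mixing over a typical rotation, over an algebraic one, or over one with bounded partial quotients.

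A function on the closed square $[0,1]^2$ defines a roof with $\cX=\cY=\{0\}$. For such a function let
$$
C_f:=f(0,0)-f(1,0)-f(0,1)+f(1,1),
$$
which equals $\int f_{xy}$ when $f$ is $C^2$. The next theorem shows that the conclusion of Theorem \ref{th1} is generic, and identifies the obstruction to it for polynomials.

\begin{theorem}\label{th2}
{\rm (a)} Let $f$ be a polynomial, positive on $[0,1]^2$, with $(A_f,B_f)\neq(0,0)$. If $C_f\neq0$, then $(T^{\omega,f}_t)$ is mixing for every ergodic $\omega$. If $C_f=0$, then it is not mixing for a residual set of $\omega$.

{\rm (b)} For $1\le r<\infty$ there is a residual set of positive $f\in C^r([0,1]^2)$ such that $(T^{\omega,f}_t)$ is mixing for every ergodic $\omega$.
\end{theorem}

Linear roofs have $C_f=0$, so for them the answer has to depend on $\omega$. As recorded in \cite{FL2}, Katok conjectured that a linear roof may already be enough for mixing, and \cite{FL2} confirms this for the special vectors described above. We determine exactly when it is so. Let $(q_j)$ be the denominators of the convergents of $\alpha$, and for $n\in\N$ let
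$$
\ell_\alpha(n):=\min\{r:\ n=\pm q_{j_1}\pm\dots\pm q_{j_r}\},
$$
where repeated indices are allowed.

\begin{theorem}\label{th3}
Let $f(x,y)=A\{x\}+B\{y\}+f_0$ be a roof with $AB\neq0$, and let $\omega=(\alpha,\beta)$ be ergodic. Then $(T^{\omega,f}_t)$ is mixing if and only if
\begin{equation}\label{arith}
\ell_\alpha(n)+\ell_\beta(n)\to\infty\quad\text{as }n\to\infty.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor1}
Condition \eqref{arith} holds, and so the flows of Theorem \ref{th3} are mixing,
\begin{itemize}
\item[$(i)$] for every ergodic $(\alpha,\beta)$ with algebraic coordinates;
\item[$(ii)$] for every irrational $\alpha$ and almost every $\beta$.
\end{itemize}
\end{corollary}

For instance, the flow under $1+\{x\}+\{y\}$ over the rotation by $(\sqrt2,\sqrt3)$ is mixing. Part $(i)$ is an analogue of the theorem of Senge and Straus \cite{SS} on integers with few digits in two bases; see \cite{ShS} for related results on quadratic irrationals. We do not decide whether {\em every} roof with $A_fB_f\neq0$ gives a mixing flow over almost every rotation.

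Our proofs do not use large stretch. They use the {\em drift}, that is, the time lag between two nearby orbits, on scales at which it stays bounded. The idea of constraining joinings by such a drift is due to Ratner \cite{Ra}. Producing the nearby orbit by a measure preserving map close to the identity comes from the disjointness criterion of Kanigowski, Lema\'nczyk and Ulcigrai \cite{KLU}. Dong and Kanigowski \cite{DK} applied it to one-dimensional von Neumann flows, taking translations of the base as these maps and splitting the drift into a linear term and jumps as in \cite{FL1}. We use the same maps and the same splitting, but apply them to the weak limits of the flow itself. We show that if the flow is not mixing, then all bounded drifts are concentrated in a window of one fixed size. For Theorems \ref{th1} and \ref{th2} this is ruled out by an argument in the spirit of Schmidt's theorem \cite{Sc1} that a sequence in $[0,1)$ has bounded remainder for at most countably many intervals $[0,t)$. For Theorem \ref{th3} it is ruled out by the Littlewood--Offord inequality.

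\medskip
\textbf{Plan of the paper.} Section \ref{sec:def} fixes the notation and contains two preliminary lemmas. In Section \ref{sec:crit} we show that all von Neumann flows are mildly mixing and deduce our mixing criterion. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec:all}, Theorem \ref{th3} in Section \ref{sec:lin}, and Corollary \ref{cor1} in Section \ref{sec:cor}.

\section{Definitions and notations}\label{sec:def}

\subsection{Special flows and drifts}

Let $\lambda$ be Lebesgue measure on $\T^2$, and let $\|t\|$ be the distance from $t$ to $\Z$. We take $f$ right continuous in each variable and put $\bar f:=\int f\,d\lambda$. The Birkhoff sums $f^{(n)}$, $n\in\Z$, are defined by $f^{(0)}=0$ and $f^{(n+1)}=f^{(n)}+f\circ R^n$. The flow acts on
$$
Y:=\{(z,s):\ z\in\T^2,\ 0\le s<f(z)\}.
$$
It preserves the normalized Lebesgue measure $\mu$ and is ergodic. For $z\in\T^2$ and $u\in\R$ we write $[z,u]:=T_u(z,0)$. Then
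\begin{equation}\label{ident}
[z,u]=[R^nz,\,u-f^{(n)}(z)]\qquad(n\in\Z).
\end{equation}

Let $\cC$ be the space of continuous functions compactly supported in the set of $(z,s)$ with $z$ off the lines and $0<s<f(z)$. It is dense in $L^2(\mu)$. We extend $\psi\in\cC$ by zero to a uniformly continuous function on $\T^2\times\R$. Then
\begin{equation}\label{sum}
\psi([z,u])=\sum_{j\in\Z}\psi\big(R^jz,\,u-f^{(j)}(z)\big),
\end{equation}
with at most one non-zero term. In particular $t\mapsto\psi(T_t\xi)$ is uniformly continuous, uniformly in $\xi\in Y$.

The {\em drift} of $w\in\R^2$ at time $n$ is the function
$$
D_{n,w}(z):=f^{(n)}(z+w)-f^{(n)}(z).
$$
For $z=(x,y)$ and $s<s'$ define a counting measure on $Z$ by
$$
\nu_{n,z}(s,s']:=\sum\delta_{(x',\,y+j\beta)},
$$
where the sum is over $x'\in\cX$ and $0\le j<n$ with $x'-j\alpha\in(x+s/n,\,x+s'/n]$. The mean over $z$ of its total mass is $|\cX|(s'-s)$.

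The functions $f$ and $f_x$ are Riemann integrable, so their ergodic averages converge uniformly. Integrating $f_x^{(n)}$ along a horizontal segment and adding the jumps, we get for fixed $s>0$
\begin{equation}\label{drift}
D_{n,(s/n,0)}(z)=sA_f+\int_ZJ\,d\nu_{n,z}(0,s]+o(1)\qquad(n\to\infty),
\end{equation}
uniformly in $z$. In particular these drifts are bounded in $L^1(\lambda)$.

The following is a variant of Kochergin's argument \cite{Ko}.

\begin{lemma}\label{lem:non}
If $\liminf_{n\to\infty}\|f^{(n)}-n\bar f\|_{L^2}<\infty$, then the flow is not mixing.
\end{lemma}

\begin{proof}
Take $n_k\to\infty$ with $\|f^{(n_k)}-n_k\bar f\|_{L^2}\le C$ and $n_k\omega\to v\in\T^2$. Divide $\T^2$ into squares of side $\delta$. By Chebyshev's inequality, after passing to a subsequence, there is a square $U$ such that for every $k$ we have $|f^{(n_k)}-n_k\bar f|\le2C$ on at least $3/4$ of $U$. Let $U'$ be the $\delta$-neighbourhood of $U+v$, and put
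$$
S:=U\times[0,\inf f),\qquad S':=\{[z,u]:\ z\in U',\ |u|\le2C+\inf f\}.
$$
By \eqref{ident}, $\mu(S\cap T_{-n_k\bar f}S')\ge\frac34\mu(S)$ for large $k$. But $\mu(S')<\frac12$ if $\delta$ is small.
\end{proof}

\subsection{Joinings}

Let $\cJ$ be the set of {\em self-joinings} of the flow, i.e.\ of $(T_t\times T_t)$-invariant measures on $Y\times Y$ with both marginals equal to $\mu$. It is compact and metrizable in the topology in which the maps $\rho\mapsto\int\varphi\otimes\psi\,d\rho$, $\varphi,\psi\in L^2(\mu)$, are continuous. We fix a metric $\mathrm{dist}$ on it. Almost all ergodic components of an element of $\cJ$ belong to $\cJ$.

The group $\R$ acts continuously on $\cJ$ by $\rho^s:=(\mathrm{Id}\times T_s)_*\rho$. If $\Delta$ is the diagonal joining, then the flow is mixing if and only if $\Delta^t\to\mu\otimes\mu$ as $t\to+\infty$. The flow is {\em mildly mixing} if every $h\in L^2(\mu)$ with $\liminf_{t\to\infty}\|h\circ T_t-h\|_2=0$ is constant.

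\subsection{A Diophantine lemma}

Let $\alpha=[0;a_1,a_2,\dots]$ have convergents $p_j/q_j$, with $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put $\epsilon_j:=q_j\alpha-p_j$. Recall that $|\epsilon_j|<1/q_{j+1}$ and $q_{j+2}\ge2q_j$ for $j\ge0$. For $n\in\N$ let $\theta_j=\theta_j(n)\in[-\frac12,\frac12)$ be congruent to $nq_j\alpha$ modulo $1$, and let
$$
b_j(n):=\frac{q_{j+1}}{q_j}\,|\theta_j(n)|\quad(j\ge0),\qquad
M_\alpha(n):=\sum_{j:\ b_j(n)\ge1/3}b_j(n).
$$

\begin{lemma}\label{lem:dio}
{\rm (a)} If $n=\pm q_{j_1}\pm\dots\pm q_{j_r}$, then $b_i(n)\le\sum_{s=1}^r2^{(1-|i-j_s|)/2}$ for all $i$. Consequently $M_\alpha(n)\le9\ell_\alpha(n)$.

{\rm (b)} We have $n=\sum_je_jq_j$ with integers $e_j$ such that $\sum_j|e_j|\le9M_\alpha(n)$ and $e_j=0$ whenever $q_j\ge2n$. Consequently $\ell_\alpha(n)\le9M_\alpha(n)$.
\end{lemma}

\begin{proof}
(a) For $i\le j$ we have $\|q_iq_j\alpha\|\le q_i/q_{j+1}$. Hence $b_i(q_j)\le q_j/q_i$ if $j\le i$, and $b_i(q_j)\le q_{i+1}/q_{j+1}$ if $j>i$. In both cases $b_i(q_j)\le2^{(1-|i-j|)/2}$, and the sum of these bounds over $i$ is less than $9$. The triangle inequality for $\|\cdot\|$ gives the claim.

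(b) For $j\ge0$ put $e_j:=(-1)^{j+1}(\theta_{j+1}-a_{j+1}\theta_j-\theta_{j-1})$. This is an integer, because $\epsilon_{j+1}=a_{j+1}\epsilon_j+\epsilon_{j-1}$. If $q_j\ge2n$, then $\theta_i=n\epsilon_i$ for all $i\ge j-1$, so $e_j=0$.

We have $|e_j|\le b_{j-1}+b_j+b_{j+1}$, with $b_{-1}:=0$. If $e_j\ne0$, the largest of these three numbers is at least $|e_j|/3\ge1/3$. Each index occurs for at most three values of $j$, so $\sum|e_j|\le9M_\alpha(n)$.

Finally let $W_j:=(-1)^j(q_{j+1}\theta_j-q_j\theta_{j+1})$. Then $W_{-1}=0$ and $W_j-W_{j-1}=e_jq_j$. For large $j$ we have $W_j=(-1)^jn(p_{j+1}q_j-p_jq_{j+1})=n$.
\end{proof}

\section{Mixing criterion}\label{sec:crit}

Given $t_k\to+\infty$, put
$$
n_k:=\lfloor t_k/\bar f\rfloor,\qquad V_k:=1+\sup_z|f^{(n_k)}(z)-t_k|.
$$
Note that $V_k=o(n_k)$.

\begin{definition}\rm
A sequence $(w_k)\subset\R^2$ is {\em admissible} if $V_k|w_k|\to0$ and the drifts $D_k:=D_{n_k,w_k}$ are bounded in $L^1(\lambda)$.
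\end{definition}

By \eqref{drift}, the sequence $w_k=(s/n_k,0)$ is admissible for every $s>0$.

\begin{lemma}\label{lem:shadow}
If $(w_k)$ is admissible and $\psi\in\cC$, then, as functions of $(z,s)\in Y$,
$$
\psi([z+w_k,\,s+t_k])-\psi([z,\,s+t_k-D_k(z)])\to0\quad\text{in measure.}
$$
\end{lemma}

\begin{proof}
By \eqref{ident}, the two points are $[z'+w_k,u]$ and $[z',u]$, where $z'=R^{n_k}z$ and
$$
u=s+t_k-f^{(n_k)}(z+w_k)=O(V_k).
$$
So only indices $|j|\le CV_k$ contribute to \eqref{sum}, with $C$ depending only on $f$. Outside a set of $z$ of measure $O(V_k|w_k|)$, none of the segments from $R^jz'$ to $R^jz'+w_k$, $|j|\le CV_k$, meets the lines. For such $z$ and $j$ we have $f^{(j)}(z'+w_k)-f^{(j)}(z')=O(V_k|w_k|)$. The lemma follows from \eqref{sum} and the uniform continuity of $\psi$.
\end{proof}

In \cite{FL2} the next statement is proved for bounded partial quotients and a restricted class of roofs.

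\begin{proposition}\label{prop:mild}
Every von Neumann flow is mildly mixing.
\end{proposition}

\begin{proof}
By symmetry we may assume $A_f\ne0$. Suppose that $h\circ T_{t_k}\to h$ in $L^2$, where $t_k\to+\infty$. Fix $0<\epsilon<1/|\cX|$, and let
$$
w_k:=(\epsilon/n_k,0),\qquad G_k:=\{z:\ \nu_{n_k,z}(0,\epsilon]=0\}.
$$
Then $\lambda(G_k)\ge1-\epsilon|\cX|$ and $\lambda(G_k\triangle RG_k)\le2\epsilon|\cX|/n_k$. Along a subsequence, $1_{G_k}$ therefore converges weak-$*$ to an $R$-invariant function, which is a positive constant. By \eqref{drift}, $D_k=\epsilon A_f+o(1)$ on $G_k$.

Take $\eta>0$ and $\psi\in\cC$ with $\|h-\psi\|_2<\eta$. For large $k$ we have $\|\psi\circ T_{t_k}-\psi\|_2<3\eta$. The map $(z,s)\mapsto(z+w_k,s)$ preserves Lebesgue measure and sends all of $Y$, except a set of measure $o(1)$, into $Y$. Hence $\psi([z+w_k,s+t_k])$ is within $3\eta+o(1)$ of $\psi(z,s)$ in $L^2(\mu)$. By Lemma \ref{lem:shadow}, on the part of $Y$ above $G_k$ the same function is within $o(1)$ of $\psi\circ T_{t_k-\epsilon A_f}$, and so within $3\eta+o(1)$ of $\psi\circ T_{-\epsilon A_f}$. As $\eta$ is arbitrary,
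$$
\int_Y1_{G_k}(z)\,|h-h\circ T_{-\epsilon A_f}|^2\,d\mu\to0.
$$
Since the weak-$*$ limit of $1_{G_k}$ is a positive constant, $h=h\circ T_{-\epsilon A_f}$. This holds for all small $\epsilon$, so $h$ is invariant and hence constant.
\end{proof}

We can now state the criterion. It is important that $c$ and $K$ do not depend on the admissible sequences.

\begin{proposition}\label{prop:crit}
Assume that a von Neumann flow is not mixing. Then there are $t_k\to+\infty$ and $c,K>0$ such that the following holds for $(t_k)$ and for each of its subsequences. If $N\in\N$ and $(w^1_k),\dots,(w^N_k)$ are admissible, with drifts $D^1_k,\dots,D^N_k$, then
\begin{equation}\label{conc}
\liminf_{k\to\infty}\frac1{N^2}\sum_{i,j=1}^N\lambda\big(|D^i_k-D^j_k|\le K\big)\ge c.
\end{equation}
\end{proposition}

\begin{proof}
Choose $t_k\to+\infty$ with $\Delta^{t_k}\to\rho\ne\mu\otimes\mu$. Let $\Pi$ be the measure on $\cJ$ which gives the ergodic decomposition of $\rho$. It is not the point mass at $\mu\otimes\mu$.

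\textbf{Definition of $c$ and $K$:} We first note that every $\rho'\in\cJ\setminus\{\mu\otimes\mu\}$ satisfies
$$
\liminf_{|s|\to\infty}\mathrm{dist}(\rho'^{\,s},\rho')>0.
$$
Indeed, write $\int\varphi\otimes\psi\,d\rho'=\int(\Phi\varphi)\,\psi\,d\mu$ with a bounded operator $\Phi$. If $\rho'^{\,s_l}\to\rho'$ and $|s_l|\to\infty$, then $(\Phi\varphi)\circ T_{-s_l}\to\Phi\varphi$ weakly. The norms are equal, so the convergence is strong. By Proposition \ref{prop:mild} every $\Phi\varphi$ is constant, i.e.\ $\rho'=\mu\otimes\mu$.

Hence for some $\epsilon,K_0>0$ the closed set
$$
\{\rho':\ \mathrm{dist}(\rho'^{\,s},\rho')\ge\epsilon\text{ for all }|s|>K_0\}
$$
has positive $\Pi$-measure. Choose in it a Borel set $G$ of diameter less than $\epsilon$ with $\Pi(G)>0$. Then
\begin{equation}\label{wander}
\rho'\in G\ \text{ and }\ \rho'^{\,s}\in G\quad\Longrightarrow\quad|s|\le K_0.
\end{equation}
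Put $K:=K_0+1$ and $c:=\Pi(G)^2\,\bar f/\sup f$.

\textbf{The limit measure:} Regard the drifts as functions on $Y$, and let $P_k$ be the law of
$$
\xi\mapsto\big(\xi,\ T_{t_k}\xi,\ D^1_k(\xi),\dots,D^N_k(\xi)\big)
$$
under $\mu$. These laws are tight. Pass to a subsequence which realizes the lower limit in \eqref{conc} and along which $P_k\to P$ weakly. The first two marginals of each $P_k$ equal $\mu$. Therefore the integrals of $\varphi\otimes\psi\otimes\chi$ converge for all $\varphi,\psi\in L^2(\mu)$ and all bounded continuous $\chi$ on $\R^N$. In particular $P$ projects to $\rho$ on $Y\times Y$.

By the cocycle identity,
$$
\|D^i_k\circ R-D^i_k\|_1\le2\|f(\cdot+w^i_k)-f\|_1\to0.
$$
So $D^i_k\circ T_r-D^i_k\to0$ in measure for each $r\in\R$, and $P$ is invariant under $T_r\times T_r\times\mathrm{Id}$.

Let $\varphi,\psi\in\cC$. Substituting $z+w^i_k$ for $z$, and using the uniform continuity of $\varphi$ and Lemma \ref{lem:shadow}, we get
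\begin{align*}
\int\varphi\cdot\psi\circ T_{t_k}\,d\mu
&=\frac1{\bar f}\int_{\T^2\times\R}\varphi(z+w^i_k,s)\,\psi([z+w^i_k,s+t_k])\,dz\,ds\\
&=\int\varphi(\xi)\,\psi(T_{-d_i}\xi')\,dP_k(\xi,\xi',d)+o(1).
\end{align*}
For bounded $d_i$, the function $\psi(T_{-d_i}\xi')$ is a uniform limit of finite sums $\sum_l\chi_l(d_i)\psi(T_{s_l}\xi')$ with continuous $\chi_l$. By tightness we may thus pass to the limit. We obtain that
\begin{equation}\label{extra}
\text{for each $i$, the law of $(\xi,T_{-d_i}\xi')$ under $P$ is }\rho.
\end{equation}

\textbf{Main estimate:} The coordinate $d$ is invariant, so the ergodic decomposition of $P$ has the form
$$
P=\int\rho_e\otimes\delta_{d(e)}\,d\pi(e),
$$
with ergodic joinings $\rho_e$. By \eqref{extra}, $\rho=\int\rho_e^{-d_i(e)}\,d\pi(e)$, and the joinings under this integral are ergodic. By uniqueness of the ergodic decomposition, each event $E_i:=\{e:\rho_e^{-d_i(e)}\in G\}$ has measure $\Pi(G)$. By \eqref{wander}, $|d_i-d_j|\le K_0$ on $E_i\cap E_j$. The Cauchy--Schwarz inequality gives
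$$
\frac1{N^2}\sum_{i,j}P(|d_i-d_j|\le K_0)\ge\int\Big(\frac1N\sum_i1_{E_i}\Big)^2d\pi\ge\Pi(G)^2.
$$
The sets $\{|d_i-d_j|<K\}$ are open, and the projection of $\mu$ to $\T^2$ has density $f/\bar f$. This gives \eqref{conc}.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec:all}

For $\zeta\in Z$ and $h\in\T$ we write $\zeta+h$ for $\zeta+(0,h)$. Given a finite positive measure $\nu$ on $Z$, put
$$
g_\nu(h):=A_f+\int J(\zeta+h)\,d\nu(\zeta),\qquad
\kappa_\nu(h):=\int J'(\zeta+h)\,d\nu(\zeta).
$$
We disregard the countably many $h$ for which $\nu$ has an atom $\zeta$ with $\zeta+h\in\cX\times\cY$.

\begin{definition}\rm
A roof $f$ is {\em degenerate} if there is a finite positive measure $\nu$ on $Z$, possibly zero, such that $\{h:g_\nu(h)=\kappa_\nu(h)=0\}$ has positive Lebesgue measure.
\end{definition}

This notion does not involve the rotation.

\subsection{Non-degenerate roofs give mixing}

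\begin{proposition}\label{prop:nondeg}
If $A_f\ne0$ and $f$ is not degenerate, then $(T^{\omega,f}_t)$ is mixing for every ergodic $\omega$.
\end{proposition}

\begin{proof}
Assume that the flow is not mixing, and let $t_k,c,K$ be given by Proposition \ref{prop:crit}. We will show that $f$ is degenerate.

\textbf{Step 1. A stationary limit.} Let $\Omega$ be the space of sequences $\bnu=(\nu_u)_{u\in\Z}$ of finite counting measures on $Z$, with the product of the weak topologies. Let $\theta$ be the shift on $\Omega$, and let $r_h$ translate all the $\nu_u$ by $h$.

Consider the law of $(\nu_{n_k,z}(u,u+1])_{u\in\Z}$, where $z$ is distributed according to $\lambda$. It is invariant under $\theta$ and $r_h$, which correspond to translating $z$ by $(1/n_k,0)$ and by $(0,h)$. Each coordinate has mean mass $|\cX|$, so these laws are tight. Passing to a subsequence, we obtain a limit $P$. It is invariant under $\theta$ and all $r_h$, and $\int\nu_0(Z)\,dP\le|\cX|$.

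The measure $\int\nu_0\,dP$ is invariant under vertical translations, so it has no atoms. Hence
$$
F(\bnu):=A_f+\int J\,d\nu_0
$$
is $P$-almost everywhere continuous. It is also integrable. Write $F^{(i)}$ for its Birkhoff sums under $\theta$. By \eqref{drift}, the drifts of $w^i_k=(i/n_k,0)$, $1\le i\le N$, converge jointly in law to $(F^{(1)},\dots,F^{(N)})$. So \eqref{conc} gives
\begin{equation}\label{concP}
\frac1{N^2}\sum_{i,j=1}^NP\big(|F^{(i)}-F^{(j)}|\le K\big)\ge c\qquad\text{for all }N.
\end{equation}

\textbf{Step 2. A coboundary.} We claim that there are a $\theta$-invariant Borel set $E$ with $P(E)>0$ and a Borel function $\tau$ such that
\begin{equation}\label{cob}
F=\tau\circ\theta-\tau\quad\text{on }E.
\end{equation}
The argument is standard, cf.\ \cite{AW}. The map $\Theta(\bnu,t)=(\theta\bnu,t+F(\bnu))$ preserves $P\otimes\Leb$. If $\chi$ is the indicator of $\Omega\times[-K,K]$, then
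$$
\langle\chi\circ\Theta^i,\chi\circ\Theta^j\rangle\ge K\,P(|F^{(i)}-F^{(j)}|\le K).
$$
By \eqref{concP} and the mean ergodic theorem, the averages of $\chi\circ\Theta^i$ converge in $L^2$ to a non-zero invariant function $U\ge0$. It is integrable by Fatou's lemma. Let $E$ be the set on which $0<\int U(\bnu,t)\,dt<\infty$, and let $\tau(\bnu)$ be the smallest median of the measure $U(\bnu,t)\,dt$. The invariance of $U$ gives \eqref{cob}, after removing a null set from $E$.

\textbf{Step 3. Translating the coboundary.} Put $E_h:=r_h^{-1}E$, $\tau_h:=\tau\circ r_h$ and
$$
F_h(\bnu):=F(r_h\bnu)=A_f+\int J(\zeta+h)\,d\nu_0(\zeta).
$$
Then $F_h=\tau_h\circ\theta-\tau_h$ on the $\theta$-invariant set $E_h$, and $P(E_h)=P(E)$. By Fubini's theorem, $(P,\theta)$ has an ergodic component $Q$ such that the measure $\nu:=\int\nu_0\,dQ$ is finite and the set
$$
H:=\{h\in\T:\ Q(E_h)=1\}
$$
has positive Lebesgue measure. For $h\in H$ the sums $F_h^{(u)}$ are bounded in $Q$-probability. By the ergodic theorem,
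$$
g_\nu(h)=\int F_h\,dQ=0\qquad(h\in H).
$$

\textbf{Step 4. Comparing nearby translates.} The map $h\mapsto\tau_h$ is measurable, with values in the separable space of measurable functions with convergence in $Q$-probability. By Lusin's theorem it is continuous on a compact set $H'\subset H$ of positive measure. Let $Z_{h,\eta}$ be the set of $(x,y)\in Z$ such that the arc $[y+h,y+h+\eta]$ meets $\cY$. Almost every $h\in H'$ is a limit from the right of points of $H'$. By Lebesgue's differentiation theorem, almost every $h$ also satisfies
$$
M(h):=\sup_{0<\eta<1}\eta^{-1}\nu(Z_{h,\eta})<\infty.
$$
Fix such an $h$, and fix $\epsilon>0$ with $\epsilon M(h)<1$. Let $\eta\downarrow0$ with $h+\eta\in H'$, and put $u:=\lfloor\epsilon/\eta\rfloor$. Since $\tau_{h+\eta}\to\tau_h$ in probability and $\theta$ preserves $Q$,
\begin{equation}\label{tozero}
F_{h+\eta}^{(u)}-F_h^{(u)}=(\tau_{h+\eta}-\tau_h)\circ\theta^u-(\tau_{h+\eta}-\tau_h)\to0\quad\text{in probability.}
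\end{equation}

On the other hand, with probability at least $1-u\,\nu(Z_{h,\eta})\ge1-\epsilon M(h)>0$, none of the counting measures $\nu_0,\dots,\nu_{u-1}$ charges $Z_{h,\eta}$. On this event
$$
F_{h+\eta}^{(u)}-F_h^{(u)}=\eta\sum_{l<u}\int J'(\zeta+h)\,d\nu_l(\zeta)+o(\eta)\sum_{l<u}\nu_l(Z).
$$
By the ergodic theorem, the right-hand side tends in probability to $\epsilon\kappa_\nu(h)$. Comparing with \eqref{tozero}, we get $\kappa_\nu(h)=0$.

Thus $g_\nu=\kappa_\nu=0$ almost everywhere on $H'$, and $f$ is degenerate.
\end{proof}

\subsection{Roofs which are not degenerate}

\begin{proof}[Proof of Theorem \ref{th1}]
If $J'$ has a constant strict sign, then $\kappa_\nu(h)=0$ forces $\nu=0$. But then $g_\nu(h)=A_f\ne0$. So $f$ is not degenerate, and Proposition \ref{prop:nondeg} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}{\rm (a)} when $C_f\ne0$]
Exchanging the coordinates if necessary, we assume $A_f\ne0$. Here $Z=\T$, and $J(y)=f(0,y)-f(1,y)$ is a polynomial on $[0,1)$. Put $c_l:=\partial^lJ(0)-\partial^lJ(1)$. Then $c_0=C_f\ne0$, so $J$ has degree $d\ge1$.

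Suppose that $g_\nu=\kappa_\nu=0$ on a set $H$ of positive measure. Then $\nu\ne0$, since $A_f\neq0$. Put
$$
G_l(h):=\int\partial^lJ(\{y+h\})\,d\nu(y).
$$
The function $G_l$ has bounded variation, and its distributional derivative is $G_{l+1}+c_l\check\nu$, where $\check\nu$ is the image of $\nu$ under $y\mapsto-y$. Let $\varrho$ be the density of the absolutely continuous part of $\check\nu$. Then
$$
G_l'=G_{l+1}+c_l\varrho\quad\text{almost everywhere.}
$$
If $G_l$ is constant almost everywhere on $H$, then $G_l'=0$ almost everywhere on $H$. On $H$ we have $G_0=-A_f$ and $G_1=0$. The equation for $l=0$ therefore gives $\varrho=0$ almost everywhere on $H$. By induction, $G_l=0$ almost everywhere on $H$ for every $l\ge1$.

But $G_d$ is a non-zero constant. So $f$ is not degenerate, and Proposition \ref{prop:nondeg} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}{\rm (b)}]
We work in the open dense set of positive $f\in C^r([0,1]^2)$ with $A_f\ne0$. For $M\in\N$ let $\mathcal K_M$ consist of those $f$ for which some $\nu$ of mass at most $M$ satisfies
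$$
\Leb\{g_\nu=\kappa_\nu=0\}\ge1/M.
$$
The set $\mathcal K_M$ is closed. Indeed, let $f_k\to f$ with $f_k\in\mathcal K_M$. We may assume that the corresponding measures converge weakly to some $\nu$. The corresponding functions $g$ and $\kappa$ then converge at every $h$ with $\nu(\{-h\})=0$. Up to a countable set, the upper limit of their common zero sets is thus contained in $\{g_\nu=\kappa_\nu=0\}$. This upper limit has measure at least $1/M$.

Polynomials with $C_f\ne0$ are dense, and we have just seen that they are not degenerate. So $\mathcal K_M$ is nowhere dense. Proposition \ref{prop:nondeg} applies outside $\bigcup_M\mathcal K_M$.
\end{proof}

\subsection{Polynomials with $C_f=0$}

\begin{proof}[Proof of Theorem \ref{th2}{\rm (a)} when $C_f=0$]
We use Fibonacci lattices, as in the theory of numerical integration \cite{Za}. Write $\bar k:=\max(1,|k|)$, and let $\mathsf B_i$ be the Bernoulli polynomials. In the expansion of $f$ in the products $\mathsf B_i(x)\mathsf B_j(y)$, the coefficient of $\mathsf B_1(x)\mathsf B_1(y)$ is $\int f_{xy}=0$. For $i\ge1$ the Fourier coefficients of $\mathsf B_i$ are $O(\bar k^{-i})$, and those of $\mathsf B_0$ vanish for $k\neq0$. Hence
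$$
|\hat f(k,l)|\le C\big(\bar k^{-1}\bar l^{-2}+\bar k^{-2}\bar l^{-1}\big).
$$

Let $q'<q$ be consecutive Fibonacci numbers, and let $\Lambda:=\{(k,l)\in\Z^2:\ q\mid k+lq'\}$. The partial quotients of $q'/q$ are at most $2$, so $|l|\,\|lq'/q\|\ge\frac14$ for $0<|l|<q$. It follows that
\begin{equation}\label{zar}
\bar k\,\bar l\ge q/4\qquad\text{on }\Lambda\setminus\{0\}.
\end{equation}
For fixed $l$, the numbers $k$ with $(k,l)\in\Lambda$ form one residue class modulo $q$. By \eqref{zar}, the sum of $\bar k^{-2}$ over the points of $\Lambda\setminus\{0\}$ with this $l$ is $O(\bar l^{\,2}/q^2)$. The same holds with $k$ and $l$ exchanged. Consequently, for the rotation by $\omega_{q,u}:=(u/q,uq'/q)$ with $\gcd(u,q)=1$,
$$
\|f^{(q)}-q\bar f\|_2^2=q^2\sum_{\Lambda\setminus\{0\}}|\hat f(k,l)|^2\le C',
$$
where $C'$ does not depend on $q$ and $u$.

The points $\omega_{q,u}$ equidistribute in $\T^2$ as $q\to\infty$. Indeed, the average over $u$ of the character $(k,l)\ne0$ is a normalized Ramanujan sum. Its modulus is at most $1/\phi(d)$, where $\phi$ is Euler's function and $d$ is the order of $k+lq'$ modulo $q$. Since $(dk,dl)\in\Lambda$, \eqref{zar} shows that $d\to\infty$.

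For fixed $n$ the norm $\|f^{(n)}-n\bar f\|_2$ is continuous in $\omega$. So for each $N$ the set of $\omega$ such that $\|f^{(n)}-n\bar f\|^2_2<C'+1$ for some $n\ge N$ is open and dense. Lemma \ref{lem:non} applies to every ergodic $\omega$ in the intersection of these sets.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec:lin}

Let $\sigma(x):=\{x\}-\frac12$, and let $\sigma_\alpha^{(n)}$ denote its Birkhoff sums over the rotation by $\alpha$. The Denjoy--Koksma inequality gives $|\sigma_\alpha^{(q_j)}|\le2$, and so $|\sigma_\alpha^{(n)}|\le2\ell_\alpha(n)$. Since $f^{(n)}-n\bar f=A\sigma^{(n)}_\alpha(x)+B\sigma^{(n)}_\beta(y)$, we get
\begin{equation}\label{DK}
\sup|f^{(n)}-n\bar f|\le2|A|\,\ell_\alpha(n)+2|B|\,\ell_\beta(n).
\end{equation}
By Lemma \ref{lem:non}, condition \eqref{arith} is necessary for mixing. In the rest of this section we prove that it is sufficient.

\subsection{Drifts of the sawtooth function}

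Fix $n$. For an integer $l\ge0$ put
$$
\Gamma_l(x):=\sigma_\alpha^{(n)}(x+l\alpha)-\sigma_\alpha^{(n)}(x)=\sigma_\alpha^{(l)}(x+n\alpha)-\sigma_\alpha^{(l)}(x).
$$
Thus $A\Gamma_l$ is the drift at time $n$ of the horizontal vector of length $\|l\alpha\|$ which is congruent to $(l\alpha,0)$. We have
\begin{equation}\label{coc}
\Gamma_{l+l'}(x)=\Gamma_l(x)+\Gamma_{l'}(x+l\alpha).
\end{equation}

\begin{lemma}\label{lem:saw}
Let $l,l'\ge1$ and $j\ge0$.
\begin{itemize}
\item[$(i)$] $|\Gamma_l|\ge\|nl\alpha\|$ everywhere.
\item[$(ii)$] $\Gamma_{l'}(x+l\alpha)=\Gamma_{l'}(x)$ outside a set of measure $2l\|l'\alpha\|$.
\item[$(iii)$] $\|\Gamma_{q_j}\|_{L^1}\le5|\theta_j|+16q_j/q_{j+1}$.
\item[$(iv)$] $\Gamma_{lq_j}=l\,\Gamma_{q_j}$ outside a set of measure $8lq_j/q_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|t|\le\frac12$, the difference $\sigma(x+t)-\sigma(x)$ is always congruent to $t$ modulo $1$, and it equals $t$ outside a set of measure $|t|$. The first fact gives $\Gamma_l\equiv nl\alpha$ modulo $1$, which proves $(i)$. The second shows that
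$$
\Gamma_{l'}(x+\alpha)-\Gamma_{l'}(x)=\big[\sigma(x+n\alpha+l'\alpha)-\sigma(x+n\alpha)\big]-\big[\sigma(x+l'\alpha)-\sigma(x)\big]
$$
vanishes outside a set of measure $2\|l'\alpha\|$. Iterating gives $(ii)$.

Write $p,q,q'$ for $p_j,q_j,q_{j+1}$. If $\|qx\|>q/q'$, then no point $x+ip/q$ is within $1/q'$ of an integer. Hence $\sigma(x+i\alpha)=\sigma(x+ip/q)+i\epsilon_j/q$ for $0\le i<q$. Summing over $i$, we get $\sigma_\alpha^{(q)}(x)=\sigma(qx)+\mathrm{const}$. Therefore
\begin{equation}\label{model}
\Gamma_q(x)=\sigma(qx+\theta_j)-\sigma(qx)\qquad\text{if }\ \|qx\|>q/q'\ \text{ and }\ \|qx+\theta_j\|>q/q'.
\end{equation}
In particular $\Gamma_q=\theta_j$ outside a set of measure $|\theta_j|+4q/q'$. As $|\Gamma_q|\le4$, this gives $(iii)$.

Finally, suppose that both $\|qx\|$ and $\|qx+\theta_j\|$ exceed $(l+1)q/q'$. This excludes a set of measure at most $8lq/q'$. Replacing $x$ by $x+iq\alpha$, $0\le i<l$, moves $qx$ by less than $lq/q'$. By \eqref{model} we then have $\Gamma_q(x+iq\alpha)=\Gamma_q(x)$, and $(iv)$ follows from \eqref{coc}.
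\end{proof}

Call an index $j$ {\em active} if $b_j=b_j(n)\ge1/3$. For an active $j$ put
$$
l_j:=\big\lceil1/(4|\theta_j|)\big\rceil,\qquad u_j:=l_jq_j.
$$
Then $\frac14\le l_j|\theta_j|\le\frac34$ and $q_j/q_{j+1}=|\theta_j|/b_j\le3|\theta_j|$. Together with Lemma \ref{lem:saw}$(i)$, $(iii)$ and \eqref{coc}, this gives
\begin{equation}\label{unit}
|\Gamma_{u_j}|\ge\frac14,\qquad\|\Gamma_{u_j}\|_{L^1}\le40,\qquad u_j\le\frac{q_{j+1}}{b_j},\qquad\|u_j\alpha\|\le\frac1{b_jq_j}.
\end{equation}
We will also use that, uniformly in $n$,
\begin{equation}\label{low}
\sum_{i<j}b_i\le\sum_{i<j}\frac{q_{i+1}}{q_i}=o(q_j)\qquad(j\to\infty).
\end{equation}
This holds because $q_i\to\infty$ and $\sum_{i\le j}q_i\le4q_j$.

\subsection{Sufficiency of the arithmetic condition}

\begin{proof}[Proof of Theorem \ref{th3}]
Assume that \eqref{arith} holds and the flow is not mixing. Let $t_k,c,K$ be given by Proposition \ref{prop:crit}. Passing to a subsequence and exchanging the coordinates if necessary, we assume $M_\alpha(n_k)\ge M_\beta(n_k)$. By Lemma \ref{lem:dio} and \eqref{DK},
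$$
M_\alpha(n_k)\to\infty,\qquad V_k=O(M_\alpha(n_k)).
$$
Put $K':=8K/|A|+1$. We use the notation of the previous subsection with $n=n_k$.

List the active indices in decreasing order as $j_1>j_2>\cdots$, with the convention that $b_{j_s}=0$ if there are fewer than $s$ of them. By a diagonal argument we may assume that, for each $s$, the numbers $b_{j_s}$ converge in $[0,\infty]$ as $k\to\infty$.

\textbf{Case 1.} {\it One of these limits is infinite.} Take the smallest such $s$ and write $j=j_s$. As $b_j\le q_{j+1}$, we have $j\to\infty$. By \eqref{low}, $M_\alpha(n_k)=b_j+o(q_j)$. Hence \eqref{unit} gives $V_k\|u_j\alpha\|\to0$.

Fix $N>K'/c$. The horizontal vectors congruent to $(iu_j\alpha,0)$, $1\le i\le N$, form admissible sequences, by \eqref{coc} and \eqref{unit}. By Lemma \ref{lem:saw}$(iv)$ and \eqref{unit}, outside a set of measure $8N^2/b_j\to0$ we have $\Gamma_{iu_j}=i\,\Gamma_{u_j}$ for all $i\le N$. Outside this set
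$$
|A\Gamma_{iu_j}-A\Gamma_{i'u_j}|\ge|A|\,|i-i'|/4.
$$
So the left-hand side of \eqref{conc} is at most $K'/N<c$, a contradiction.

\textbf{Case 2.} {\it All the limits are finite.} Then the number of active indices tends to infinity, and so $j_s\to\infty$ for each $s$. Choose $r$, and then $g$, such that
$$
K'/\sqrt r<c/2,\qquad36r^2\,2^{r-g/2}<c/2.
$$
Let $I:=\{j_g,j_{2g},\dots,j_{rg}\}$, and for $S\subset I$ put $u_S:=\sum_{i\in S}u_i$. For $j=j_{rg}$ we have $M_\alpha(n_k)=o(q_j)$ by \eqref{low}, and $\|u_S\alpha\|\le3r/q_j$ by \eqref{unit}. Moreover $\|\Gamma_{u_S}\|_{L^1}\le40r$. So the horizontal vectors congruent to $(u_S\alpha,0)$ form $N=2^r$ admissible sequences.

If $i'<i$ belong to $I$, then $i-i'\ge g$, and \eqref{unit} gives
$$
u_{i'}\|u_i\alpha\|\le9q_{i'+1}/q_i\le18\cdot2^{-g/2}.
$$
Expand $\Gamma_{u_S}$ by \eqref{coc}, adding the $u_i$ in increasing order of $i$, and apply Lemma \ref{lem:saw}$(ii)$ to each term. Outside a set of measure $36r^2\,2^{r-g/2}<c/2$ we obtain
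\begin{equation}\label{add}
\Gamma_{u_S}(x)=\sum_{i\in S}\Gamma_{u_i}(x)\qquad\text{for all }S\subset I.
\end{equation}

We now use the Littlewood--Offord inequality in the form due to Erd\H{o}s \cite{Er}: if $r$ real numbers have modulus at least $\frac14$, then at most $\binom r{\lfloor r/2\rfloor}\le2^r/\sqrt r$ of their subset sums lie in a given half-open interval of length $\frac14$. By \eqref{unit} it applies at every $x$ satisfying \eqref{add}. At such an $x$, the proportion of pairs $(S,S')$ with
$$
|A\Gamma_{u_S}(x)-A\Gamma_{u_{S'}}(x)|\le K
$$
is at most $K'/\sqrt r<c/2$. So the left-hand side of \eqref{conc} is less than $c$. This contradiction completes the proof.
\end{proof}

\section{Proof of Corollary \ref{cor1}}\label{sec:cor}

We may assume $\alpha,\beta\in(0,1)$. By Lemma \ref{lem:dio}, an integer $n$ with $\ell_\alpha(n)\le r$ is a signed sum of at most $81r$ denominators of $\alpha$, all smaller than $2n$. The same is true for $\beta$.

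We will use Schmidt's Subspace Theorem \cite{Sc2} in the following form. Let $L_1,\dots,L_d$ be linearly independent linear forms in $d$ variables with real algebraic coefficients, and let $\epsilon>0$. Then the non-zero $X\in\Z^d$ with $\prod_i|L_i(X)|\le|X|^{-\epsilon}$ lie in finitely many proper rational subspaces.

\begin{proof}[Proof of $(i)$]
Suppose that \eqref{arith} fails. Then there are $m<m'$ and an infinite set $\cN\subset\N$ such that for $n\in\cN$
$$
n=v_1+\dots+v_m=v_{m+1}+\dots+v_{m'},\qquad1\le|v_i|<2n,
$$
where $v_i=v_i(n)$ is, up to sign, a denominator of $\gamma_i$. Here $\gamma_i=\alpha$ for $i\le m$ and $\gamma_i=\beta$ for $i>m$. Let $u_i$ be the corresponding signed numerator, and put $\xi_i:=\gamma_iv_i-u_i$. Then $|v_i\xi_i|\le1$ and $|u_i|<2n$.

Shrinking $\cN$, we may assume that $\log|v_i|/\log n\to s_i$ for each $i$. We may also assume that every rational linear relation between the $v_i$ and $u_i$ holds either for all $n\in\cN$ or for finitely many. To arrange this, take a rational subspace of minimal dimension which contains the vector $(v_i,u_i)_i$ for infinitely many $n$, and keep only those $n$.

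Let $I:=\{i:s_i>0\}$. Let $W$ be the $\Q$-span of the sequences $v_i,u_i$, $i\in I$, and let $W_\R$ be their real span. The Subspace Theorem has the following consequence.

\begin{itemize}
\item[$(*)$] Let $W'\subset W$ be spanned by some of the $v_i,u_i$. Let $L_1,\dots,L_d$ be a basis of $W'_\R$ consisting of linear combinations of these sequences with real algebraic coefficients. Then $\prod_i|L_i(n)|\ge n^{-o(1)}$.
\end{itemize}
Indeed, choose a basis of $W'$ among the $v_i,u_i$. Its values form an integer vector of size $O(n)$, which lies in any given proper rational subspace for only finitely many $n\in\cN$.

\textbf{Claim 1.} {\it There is $I_0\subset I$ such that $\{v_j,u_j:j\in I_0\}$ is a basis of $W$.}

Add the pairs $(v_i,u_i)$ one at a time. Suppose that $W'$ has a basis consisting of such pairs, and that adding $(v_i,u_i)$ raises the dimension by exactly one. As $\gamma_i$ is irrational, $\xi_i\notin W'_\R$. The sequences $v_j,\xi_j$ coming from the basis of $W'$, together with $\xi_i$, then form a basis of the larger real space. Their product has modulus at most $|\xi_i|\le n^{-s_i+o(1)}$, which contradicts $(*)$. So each pair raises the dimension by $0$ or $2$, and the claim follows.

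Let $\pi_j$, $j\in I_0$, be the $v_j$-coordinate on $W_\R$ in the basis $\{v_j,\xi_j:j\in I_0\}$. Thus $\pi_j(v_j)=1$, $\pi_j(u_j)=\gamma_j$, and $\pi_j$ vanishes on the other pairs of the basis. In particular $\pi_j(W)\subset\Q+\Q\gamma_j$.

\textbf{Claim 2.} {\it If $L\in W_\R$ has algebraic coefficients and $|L(n)|\le n^{o(1)}$, then $\pi_j(L)=0$ for all $j\in I_0$.}

Otherwise we can replace $v_j$ by $L$ in the basis. The product of the new basis has modulus at most $n^{-s_j+o(1)}$, which contradicts $(*)$.

Let $v,u$ be the sums of the $v_i$ and of the $u_i$ over $i\in I$, $i\le m$. Let $v',u'$ be the same sums over $i\in I$, $i>m$. Both $v$ and $v'$ differ from $n$ by at most $n^{o(1)}$. Claim 2 therefore applies to $v-v'$, $\alpha v-u$ and $\beta v'-u'$. It gives
$$
\pi_j(u)=\alpha\,\pi_j(v),\qquad\pi_j(u')=\beta\,\pi_j(v).
$$
So the three numbers $\pi_j(v)$, $\alpha\pi_j(v)$, $\beta\pi_j(v)$ lie in the two-dimensional $\Q$-space $\Q+\Q\gamma_j$. As $1,\alpha,\beta$ are rationally independent, $\pi_j(v)=0$. Since $\gamma_j$ is irrational, the rational coefficients of $v_j$ and $u_j$ in $v$ both vanish. This holds for all $j\in I_0$, so $v=0$. This is impossible, because $|v-n|\le n^{o(1)}$.
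\end{proof}

\begin{proof}[Proof of $(ii)$]
Fix $\alpha$ and $r\ge1$, and let $\cN_r:=\{n:\ell_\alpha(n)\le r\}$. It suffices to show that, for almost every $\beta$, only finitely many $n\in\cN_r$ satisfy $\ell_\beta(n)\le r$. There are $O(\log N)$ denominators of $\alpha$ below $2N$. So $\cN_r$ has $O((\log N)^{81r})$ elements up to $N$.

Let $(q'_j)$ be the denominators of $\beta$. By the Khintchine--L\'evy theorem, for almost every $\beta$ we have $q'_j\le e^{2j}$ for all large $j$. Take such a $\beta$, and let $n$ be a large integer which is a signed sum of at most $r$ denominators $q'_{j_s}$. Some index $0\le i\le\frac12\log n$ is at distance at least $(\log n)/(5r)$ from every $j_s$. Then $q'_i\le n$, and Lemma \ref{lem:dio}(a) gives $\|nq'_i\beta\|\le n^{-\delta}$ with $\delta=1/(20r)$. Hence $\beta$ belongs to
$$
\mathcal B_n:=\bigcup_{q\le n}\big\{\beta\in\T:\ \|q\beta\|\le1/q,\ \ \|nq\beta\|\le n^{-\delta}\big\}.
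$$
Multiplication by $q$ preserves Lebesgue measure, so the $q$-th set in this union has measure at most
$$
\Big(\frac{2n}q+2\Big)\frac{2n^{-\delta}}n\le\frac{8n^{-\delta}}q.
$$
Thus $\Leb(\mathcal B_n)\le8n^{-\delta}(1+\log n)$, which is summable over $n\in\cN_r$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\end{document}
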